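# Ax's theorem on formal subgroups in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Ax's theorem on intersections of subvarieties with formal subgroups holds over every field of characteristic $p$, as conjectured by Kowalski. It follows from a stronger form of Kowalski's theorem on special formal maps, in which both of his additional hypotheses are removed and the target is an arbitrary formal group. We also prove versions for Hasse–Schmidt fields and for principal bundles, and give applications to ordinary abelian varieties, Drinfeld exponentials and Serre–Tate coordinates.

## 1. Introduction

### 1.1. Previous results

Let $G$ be an algebraic group, $\mathcal A\subseteq\widehat G$ a formal subgroup, and $\mathcal K\subseteq\mathcal A$ an absolutely irreducible formal subvariety with Zariski closure $V$. In characteristic $0$, Ax [Ax, Theorem 1F] proved that $\mathcal A$ and $\widehat V$ lie in a formal subgroup $\mathcal B$ with
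$$\dim\mathcal B\le\dim\mathcal A+\dim V-\dim\mathcal K.\tag{1}$$
Kowalski asked whether this holds in characteristic $p$ [K1, Question 1.4]. It is the "Main Conjecture" of his 2024 survey [K2].

He also considered *special* formal maps $\mathcal F:\widehat V\to\widehat A$, where $A$ is a commutative algebraic group, that vanish on a Zariski dense formal subvariety $\mathcal W$. He asked whether such a map lands in a formal subgroup of dimension at most $\dim V-\dim\mathcal W$ [K1, Question 1.9]. His main theorem [K1, Theorem 1.11(2)] proves this over perfect fields of characteristic $p$ under two additional hypotheses:

* $\mathcal F$ is an *$A$-limit*: for every $n$, it agrees with an algebraic map up to a map factoring through the $n$-th Frobenius.
* $A$ is *integrable*: $\widehat A\cong\widehat H^m$ for a one-dimensional group $H\cong H^{(p)}$ such that every scalar is the derivative of an endomorphism of $\widehat H$.

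Over an infinite field, the second hypothesis forces $\widehat A\cong\widehat{\mathbb G}_a^m$. Even the Ax–Schanuel inequality for a formal isomorphism between $\mathbb G_m$ and an ordinary elliptic curve is left open in [K2], as the "Specific Conjecture". Versions for Hasse–Schmidt fields are described there as work in progress, with an additive and a multiplicative case announced.

More recently, Binyamini, Novikov and Saettone [BNS] proved a rigid-analytic characteristic $p$ analogue of the Ax–Schanuel theorem for principal bundles of [BCFN]. They show that the transverse image of an atypical intersection is a subgroup germ of the algebraic structure group. With a sparsity theorem for $\mathrm{PGL}_2^m$ in odd characteristic, they deduce Ax–Schanuel for the Drinfeld $j$-function.

For (1) one must also allow targets that are not completions of algebraic groups. For example, if $G$ is an abelian threefold, $\widehat G/\mathcal A$ can have dimension $1$ and height $3$.

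### 1.2. New results

Throughout, $k$ is a field of characteristic $p>0$, and $q$ denotes $p^n$.

A *germ* is the formal spectrum of a complete Noetherian local $k$-algebra with residue field $k$. A *subgerm* is a closed formal subscheme. The *image* of a morphism of germs is the smallest subgerm through which it factors. A *formal group* is a group object in germs, not necessarily smooth, commutative or algebraizable.

Let $k$ be perfect. Call a Noetherian local $k$-domain $R$ *admissible* if its residue field is $k$, it is finite over $R^p$, and $k$ is algebraically closed in $K=\operatorname{Frac}R$. The local ring of a geometrically integral variety at a rational point, singular or not, is admissible. A subgerm $\mathcal W\subseteq\operatorname{Spf}\widehat R$ is *Zariski dense* if $R\to\mathcal O_{\mathcal W}$ is injective.

For a $k$-algebra $B$, put $P_n(B)=B\otimes_{B^q}B$. A morphism $\mathcal F:\operatorname{Spf}\widehat R\to\mathcal G$ to a formal group has two pullbacks $\mathcal F_1,\mathcal F_2$ to $P_n(\widehat R)$. Put
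$$\delta_n\mathcal F=\mathcal F_1^{-1}\mathcal F_2 .$$
We call $\mathcal F$ **special** if, for every $n$, the image of $\delta_n\mathcal F$ in $\mathcal G(P_n(K\otimes_R\widehat R))$ comes from $\mathcal G(P_n(K))$. In words, all higher logarithmic derivatives of $\mathcal F$ are rational. This class contains Kowalski's special maps and his $A$-limits (§4.1).

**Theorem A.** *Let $k$ be perfect, $R$ admissible, $\mathcal G$ any formal group, and $\mathcal F:\operatorname{Spf}\widehat R\to\mathcal G$ special. Suppose that $\mathcal F=1$ on a Zariski dense integral subgerm $\mathcal W$. Then the image $\mathcal C$ of $\mathcal F$ is itself a smooth formal subgroup, and*
$$\dim\mathcal C\le\dim R-\dim\mathcal W.$$
*Equality holds if $\mathcal W$ is an irreducible component of $\mathcal F^{-1}(1)$.*

This answers [K1, Question 1.9]. The next theorem settles the Main Conjecture.

**Theorem B.** *Let $G$ be a group scheme of finite type over any field $k$ of characteristic $p$. Let $\mathcal A\subseteq\widehat G$ be a formal subgroup, and let $\mathcal K\subseteq\mathcal A$ be an integral subgerm whose Zariski closure $V$ is geometrically irreducible. Then some formal subgroup $\mathcal B\subseteq\widehat G$ containing $\mathcal A$ and $\widehat V$ satisfies (1).*

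*If $k$ is algebraically closed and $H$ is the algebraic subgroup generated by $V$, then $\widehat H\subseteq\mathcal B$ and*
$$\dim V\ge\dim\mathcal K+\dim H-\dim(\widehat H\cap\mathcal A).\tag{2}$$

Irreducibility is left implicit in the conjecture, but it is necessary. Let $\Gamma\subset\widehat{\mathbb G}_m^2$ be the graph of $x\mapsto x^\alpha$, with $\alpha\in\mathbb Z_p\setminus\mathbb Q$. For $\mathcal A=\Gamma\times\Gamma$ and $\mathcal K=(\Gamma\times1)\cup(1\times\Gamma)$, inequality (1) would read $4\le3$.

**Theorem C (Hasse–Schmidt version).** *Let $k$ be algebraically closed and $L\supseteq k$ a field. Let $\theta:L\to L[[u_1,\dots,u_\ell]]$ be a homomorphism with $\theta(a)\equiv a\bmod(u)$ and $\{a:\theta(a)=a\}=k$. Let $G$ be an algebraic group over $k$ and $\mathcal A\subseteq\widehat G$ a formal subgroup.*

*Suppose that $g\in G(L)\setminus G(k)$ and that $g^{-1}\theta(g)$ lies in $\mathcal A$ modulo every power of $(u)$. Let $H$ be the smallest algebraic subgroup with $g\in G(k)H(L)$. Then*
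$$\operatorname{trdeg}_k k(g)\ge\dim H-\dim(\widehat H\cap\mathcal A)+\max(1,\rho),$$
*where $\rho$ is the dimension of the $L$-span of the linear terms of the series $\theta(a)$, $a\in k(g)$.*

No iterativity of $\theta$ is required.

**Theorem D (principal bundles).** *Let $k$ be algebraically closed, $X$ a normal variety, $G$ a smooth connected algebraic group, and $Y\to X$ a $G$-torsor with a stratification. Let $\mathcal L$ be a formal leaf that is Zariski dense in $Y$. If $\mathcal W\subseteq\mathcal L$ is an integral subgerm whose Zariski closure $V$ dominates $X$, then*
$$\dim V\ge\dim\mathcal W+\dim[G,G].$$

The terms are recalled in §7. This is a formal counterpart of the abstract theorem of [BNS]. It needs no convergence or sparsity hypothesis, and it includes characteristic $2$.

Section 8 contains the applications, including the Specific Conjecture.

### 1.3. Method

The logarithmic derivatives of $\mathcal F$ determine a decreasing sequence of fields $K_n\subseteq K$. We show that each fixed jet of their image is defined over every $K_n$, and hence over $k$. This forces the image to be a group. Its dimension is read off from the degrees $[K:K_n]$.

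The principle that a transverse image independent of the base point is a group appears in [BCFN] and [BNS]. Intersecting algebraic functions with $q$-th powers of functions on $\mathcal W$ comes from [K1, Proposition 3.2]. Sequences of fields such as $(K_n)$ are the "power towers" of [Gr].

## 2. Preliminaries

In §§2–4 the field $k$ is perfect.

Let $\mathcal G=\operatorname{Spf}\mathcal O$ be a formal group and $B$ a $k$-algebra. We write $\mathcal G(B)$ for the group of $k$-algebra maps $\mathcal O\to B$ that kill a power of the maximal ideal. For a germ $\mathcal X$, the morphisms $\mathcal X\to\mathcal G$ form a group containing $\mathcal G(\mathcal O_{\mathcal X})$.

We regard $P_n(B)$ as a $B$-algebra through the left factor. Every element of the kernel of the multiplication map $P_n(B)\to B$ has $q$-th power zero. Since $\delta_n\mathcal F$ is trivial modulo this kernel, it lies in $\mathcal G(P_n(\widehat R))$. If $M$ is a field and $a\in M$, then
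$$1\otimes a\in M\otimes1\ \text{ in }P_n(M)\quad\Longleftrightarrow\quad a\in M^q.\tag{3}$$

We use the following standard facts.

**(S1)** Let $R$ be a Noetherian local $k$-domain with residue field $k$ that is finite over $R^p$, and let $K=\operatorname{Frac}R$. By Kunz [Ku], $R$ is excellent and $[K:K^q]=q^{\dim R}$. In particular $\widehat R$ is reduced and equidimensional. Completing the finite $R^q$-module $R$ gives
$$\widehat R=R\otimes_{R^q}\widehat R^{\,q}.$$
Finiteness over $R^p$ holds for rings of germs, local rings of varieties, their henselizations, and quotients of these.

**(S2)** The reduced subgerm of a formal group is a smooth formal subgroup [SGA3, VII$_B$, §5]. If $\mathcal A$ is a smooth normal subgroup of a smooth formal group $\mathcal N$, then $\mathcal N/\mathcal A$ is a smooth formal group, and $\mathcal N\cong(\mathcal N/\mathcal A)\times\mathcal A$ as germs over $\mathcal N/\mathcal A$. To see the latter, choose a smooth subgerm $\mathcal Z$ whose tangent space is complementary to that of $\mathcal A$. Multiplication $\mathcal Z\times\mathcal A\to\mathcal N$ is an isomorphism, so $\mathcal Z$ represents the quotient functor.

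**Lemma 2.1.** *Let $S$ be the ring of an integral germ and $L=\operatorname{Frac}S$. Then $\bigcap_nL^{p^n}$ is a finite extension of $k$.*

*Proof.* The normalization $S'$ of $S$ is local and finite over $S$. A nonzero element of $\bigcap_n L^{p^n}$ has valuation $0$ at each height-one prime of $S'$, so it lies in $S'$. Thus the field $\bigcap_n L^{p^n}$ embeds over $k$ in the residue field of $S'$, which is finite over $k$. ∎

## 3. Cocycles

Let $K\supseteq k$ be a field with $[K:K^p]=p^d<\infty$. Let $\mathcal G=\operatorname{Spf}\mathcal O$ be a formal group, and let $\mathfrak m$ be the maximal ideal of $\mathcal O$. Put $\Pi_n=K\otimes_{K^q}K\otimes_{K^q}K$.

A *cocycle* is a sequence $c_n\in\mathcal G(P_n(K))$, compatible with the surjections $P_{n+1}(K)\to P_n(K)$, such that
$$c_n^{13}=c_n^{12}\,c_n^{23}\quad\text{in }\mathcal G(\Pi_n).\tag{4}$$
The superscripts denote the three embeddings $P_n(K)\to\Pi_n$. Since $\mathcal G(K)$ is trivial, applying $a\otimes b\otimes c\mapsto ac\otimes b$ to (4) shows that exchanging the factors of $P_n(K)$ sends $c_n$ to $c_n^{-1}$.

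Let $E_n\subseteq P_n(K)$ be the image of the $K$-algebra map $K\otimes_k\mathcal O\to P_n(K)$ defined by $c_n$. It is a finite local $K$-algebra. Its maximal ideal $\mathfrak n_n$ is the image of $K\otimes_k\mathfrak m$. Put
$$K_n=\{a\in K:1\otimes a\in E_n\}.$$
This is a subring of $K$ containing $K^q$, so it is a field.

**Proposition 3.1.** *Suppose that $\bigcap_nK_n=k$. Then all $c_n$ factor through a smooth formal subgroup $\mathcal C\subseteq\mathcal G$ with the following properties.*

*(a) For each $r$, the map $K\otimes_k\mathcal O_{\mathcal C}/\mathfrak m_{\mathcal C}^r\to E_n/\mathfrak n_n^r$ is an isomorphism for all large $n$.*

*(b) $\log_p[K:K_n]=n(d-\dim\mathcal C)+O(1)$ as $n\to\infty$.*

*Proof.* **Step 1: we show that**
$$E_n=K\otimes_{K^q}K_n,\qquad K_n=K^{p^n}K_{n+1}.\tag{5}$$

Put $P=K\otimes K\otimes1\subseteq\Pi_n$. Since $c_n^{12}\in\mathcal G(P)$, equation (4) shows that $c_n^{13}(\mathcal O)$ and $c_n^{23}(\mathcal O)$ generate the same $P$-subalgebra of $\Pi_n$. Hence $E_n^{13}$ and $E_n^{23}$ have the same $P$-span.

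Choose a basis of the last tensor factor $K$ over $K^q$. It is a $K$-basis of $P_n(K)$ and a $P$-basis of $\Pi_n$. Let $(a_{ij})$ be the reduced row echelon matrix of the subspace $E_n$. The matrices $(a_{ij}\otimes1)$ and $(1\otimes a_{ij})$ have the same row span over $P$, and they have an identity matrix in the same columns. They are therefore equal. By (3), every $a_{ij}$ lies in $K^q$.

This proves the first equality in (5). The second follows because $E_{n+1}$ maps onto $E_n$. In particular the fields $K_n$ decrease.

**Step 2: construction of $\mathcal C$.** Both $c_n$ and $c_n^{-1}$ take values in $K\otimes_{K^q}K_n$. Exchanging the factors shows that $c_n$ also takes values in $K_n\otimes_{K^q}K$. Therefore
$$c_n(\mathcal O)\subseteq K_n\otimes_{K^q}K_n.$$
It follows that $K\otimes_k\mathcal O\to E_n$ is the base change to $K$ of a $K_n$-linear map
$$K_n\otimes_k\mathcal O\to K_n\otimes_{K^q}K_n.$$
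Its kernel $I_n$ is thus defined over $K_n$. Compatibility of the $c_n$ gives $I_{n+1}\subseteq I_n$.

Fix $r\ge1$. The images of the $I_n$ in the finite-dimensional space $K\otimes_k\mathcal O/\mathfrak m^r$ decrease, so they stabilize. The stable subspace is defined over every $K_n$. Its reduced echelon matrix, in a $k$-basis of $\mathcal O/\mathfrak m^r$, therefore has entries in $\bigcap_n K_n=k$. So it equals $K\otimes_kJ_r$ for a proper ideal $J_r\subset\mathcal O/\mathfrak m^r$.

The maps $J_{r+1}\to J_r$ are surjective. Hence $I=\varprojlim J_r$ is an ideal of $\mathcal O$ with image $J_r$ modulo $\mathfrak m^r$. Put $\mathcal C=\operatorname{Spf}\mathcal O/I$.

For all $n$ and $r$ we have $K\otimes I\subseteq I_n+K\otimes\mathfrak m^r$. For fixed $n$ and large $r$, the right side equals $I_n$. Thus every $c_n$ factors through $\mathcal C$. Property (a) holds by construction.

**Step 3: $\mathcal C$ is a subgroup.** The embeddings $12$ and $13$ identify $\Pi_n$ with $P_n(K)\otimes_KP_n(K)$, which contains $E_n\otimes_KE_n$. The point
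$$(c_n^{12})^{-1}c_n^{13}\in\mathcal G(E_n\otimes_KE_n)$$
equals $c_n^{23}$ in $\mathcal G(\Pi_n)$, so it kills $I$.

By (a), for given $r$ and large $n$, the algebra $E_n\otimes_KE_n$ maps onto
$$K\otimes_k(\mathcal O_{\mathcal C}/\mathfrak m_{\mathcal C}^r)\otimes_k(\mathcal O_{\mathcal C}/\mathfrak m_{\mathcal C}^r).$$
Under this map $c_n^{12}$ and $c_n^{13}$ become the two tautological points of $\mathcal C$. Since $r$ is arbitrary, $(a,b)\mapsto a^{-1}b$ maps $\mathcal C\times\mathcal C$ into $\mathcal C$. So $\mathcal C$ is a formal subgroup.

**Step 4: smoothness and dimension.** Put $e_n=\dim_K\mathfrak n_n/\mathfrak n_n^2$. By (5),
$$\mathfrak n_n/\mathfrak n_n^2=K\otimes_{K_n}\Omega_{K_n/K^q}.$$
A differential basis is the same as a $p$-basis [Ma, Theorem 26.5]. Using (5) again, for $n\ge1$ we get
$$p^{e_n}=[K_n:K^qK_n^p]=[K_n:K_{n-1}^p].$$
Consequently
$$[K_n:K^{p^n}]=p^{e_n}[K_{n-1}^p:K^{p^n}]=p^{e_n}[K_{n-1}:K^{p^{n-1}}].$$
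By (a) with $r=2$, the number $e_n$ equals the embedding dimension $e$ of $\mathcal C$ for large $n$. Hence
$$\dim_KE_n=[K_n:K^q]=p^{ne+O(1)}.\tag{6}$$

On the other hand, every element of $\mathfrak n_n$ has $q$-th power zero, and $\mathfrak m_{\mathcal C}$ has $e$ generators. So $E_n$ is a quotient of $K\otimes_k\mathcal O_{\mathcal C}/\mathfrak m_{\mathcal C}^{eq+1}$, whose dimension over $K$ is $O(q^{\dim\mathcal C})$. Comparing with (6) gives $e\le\dim\mathcal C$.

Thus $\mathcal O_{\mathcal C}$ is regular, and so it is a power series ring in $e$ variables. Property (b) follows from (6) and $[K:K^q]=q^d$. ∎

## 4. Proof of Theorem A

Let $R$ be admissible, with fraction field $K$, and put $T=K\otimes_R\widehat R$. By flatness, $\widehat R\subseteq T$. Localizing (S1) gives $T=K\otimes_{K^q}T^q$. Hence the tensor powers of $K$ over $K^q$ embed in those of $T$ over $T^q$, and
$$P_n(T)=T\otimes_KP_n(K).$$

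If $\mathcal F$ is special, there is therefore a unique $c_n\in\mathcal G(P_n(K))$ with the same image in $\mathcal G(P_n(T))$ as $\delta_n\mathcal F$. The points $\delta_n\mathcal F$ are compatible and satisfy (4), since $\mathcal F_1^{-1}\mathcal F_3=(\mathcal F_1^{-1}\mathcal F_2)(\mathcal F_2^{-1}\mathcal F_3)$. So $(c_n)$ is a cocycle. We call it the cocycle of $\mathcal F$.

**Lemma 4.1.** *If the cocycle of a special map $\mathcal F$ factors through a formal subgroup $\mathcal C$, then so does $\mathcal F$.*

*Proof.* As $\widehat R$ is reduced, it suffices to work in a quotient $B$ of $\widehat R$ by a minimal prime. That prime meets $R$ in $0$, so $T$ maps to $M=\operatorname{Frac}B$. Let $J\subseteq\mathfrak m_B$ be the ideal of $\mathcal F^{-1}(\mathcal C)$. We must show that $J=0$.

Let $\overline P$ be the image of $P_n(B)$ in $P_n(M)$. Over $\overline P$ we have $\mathcal F_2=\mathcal F_1\cdot\delta_n\mathcal F$, with $\delta_n\mathcal F\in\mathcal C(\overline P)$. Modulo $J\otimes1$, the map $\mathcal F_1$ factors through $\mathcal C$, and therefore so does $\mathcal F_2$. Thus
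$$1\otimes J\subseteq(J\otimes1)\overline P.\tag{7}$$

Suppose that $J\ne0$. Choose a discrete valuation ring $D$ with fraction field $M$ that dominates $B$ [St, Tag 00PH]. Let $\varpi$ be a uniformizer, $\kappa$ the residue field, and $f\in J$ a generator of $JD$.

Since $D$ is flat over the discrete valuation ring $D^q$, the ring $P_n(D)$ embeds in its localization $P_n(M)$. So (7) gives $1\otimes f\in(f\otimes1)P_n(D)$. The natural map
$$P_n(D)\longrightarrow\kappa\otimes_{\kappa^q}(D/\varpi^qD)$$
kills $f\otimes1$, hence also $1\otimes f$. Thus $f\in\varpi^qD$ for every $q$, a contradiction. ∎

*Proof of Theorem A.* Let $(c_n)$ be the cocycle of $\mathcal F$, and let $L=\operatorname{Frac}\mathcal O_{\mathcal W}$. By Zariski density, $T$ maps to $L$ and $K\subseteq L$.

Since $\mathcal F=1$ on $\mathcal W$, the point $c_n$ becomes trivial in $\mathcal G(P_n(L))$. Hence $E_n$ maps into $L\otimes1$, and (3) gives
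$$K_n\subseteq L^q.$$
By Lemma 2.1 and admissibility, $\bigcap_nK_n=k$. Let $\mathcal C$ be the smooth formal subgroup given by Proposition 3.1. By Lemma 4.1, $\mathcal F$ factors through $\mathcal C$.

By (S1) we have $d=\dim R$ and $L=KL^q$. Therefore
$$q^{\dim\mathcal W}=[KL^q:L^q]\le[K:K_n].$$
Proposition 3.1(b) now gives $\dim\mathcal C\le\dim R-\dim\mathcal W$.

The fibre $\mathcal F^{-1}(1)$ is defined by $\dim\mathcal C$ equations in the equidimensional complete ring $\widehat R$. So each of its components has dimension at least $\dim R-\dim\mathcal C$. This proves the assertion about equality.

It remains to show that the image is all of $\mathcal C$. Let $f\in\mathcal O_{\mathcal C}$ satisfy $\mathcal F^*f=0$. Let $h\in\widehat R\,\widehat\otimes\,\mathcal O_{\mathcal C}$ be its pullback under $(x,g)\mapsto\mathcal F(x)g$. Substituting $g=\delta_n\mathcal F$ sends $h$ to $1\otimes\mathcal F^*f=0$. So $h$ vanishes in $T\otimes_KE_n\subseteq P_n(T)$.

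By Proposition 3.1(a), $h$ vanishes in $T\otimes_k\mathcal O_{\mathcal C}/\mathfrak m_{\mathcal C}^r$ for every $r$. Since $\widehat R\subseteq T$, we get $h=0$. Restricting $x$ to the closed point gives $f=0$. ∎

### 4.1. Comparison with Kowalski's definitions

Let $G$ be an algebraic group and let $g\in G(R)$ reduce to $1$. Then $g_1^{-1}g_2\in\widehat G(P_n(R))$, so the completion $\widehat g$ is special. The composite of a special map with a homomorphism of formal groups is also special.

Suppose that $\mathcal F$ is an $A$-limit. For each $n$ there is then such a point $g\in A(R)$ for which $\mathcal F-\widehat g$ takes values in $\widehat R^{\,q}$. Thus $\delta_n\mathcal F=\delta_n\widehat g$, and $\mathcal F$ is special.

Kowalski defines special maps at a smooth point, with local parameters $t_1,\dots,t_d$. Putting $u_i=1\otimes t_i-t_i\otimes1$ gives
$$P_n(\widehat R)=\widehat R[u_1,\dots,u_d]/(u_1^q,\dots,u_d^q).$$
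Let $\theta_i$ be the automorphism $t_i\mapsto t_i+u_i$ of this ring. It preserves $P_n(R)$. His condition [K1, Remark 5.18(2)] says that each $\theta_i\mathcal F-\mathcal F$ is defined over $R[u_i]/(u_i^q)$. Then
$$\delta_n\mathcal F=\theta_1\cdots\theta_d\mathcal F-\mathcal F=\sum_i\theta_1\cdots\theta_{i-1}(\theta_i\mathcal F-\mathcal F)$$
is defined over $P_n(R)$. So his special maps are special in our sense.

## 5. Proof of Theorem B

In the next two lemmas $k$ is algebraically closed. Lemma 5.1(a) is a form of Zariski's subspace theorem. Lemmas 5.1(b) and 5.2 correspond to [K1, Propositions 4.5 and 1.5]. We include proofs.

**Lemma 5.1.** *Let $\mu:X\to Y$ be a morphism of $k$-schemes of finite type, with $X$ integral. Let $x\in X(k)$ and $y=\mu(x)$. Suppose that $\widehat X_x\to\widehat Y_y$ factors through a subgerm $\mathcal Z$.*

*(a) $\mathcal Z$ contains an irreducible component of $\widehat U_y$, where $U=\overline{\mu(X)}$.*

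*(b) If $Y$ is an algebraic group, $y=1$, and $\mathcal Z$ is a formal subgroup, then $\mathcal Z\supseteq\widehat H$, where $H$ is the algebraic subgroup generated by $\mu(X)$.*

*Proof.* (a) Let $B$ be a quotient of $\widehat{\mathcal O}_{X,x}$ by a minimal prime, and let $S\subseteq B$ be the image of $\widehat{\mathcal O}_{U,y}$. Let $L\subseteq M$ be their fraction fields. Then $k(U)\subseteq L$, and $M=k(X)M^q$ by (S1).

Choose a transcendence basis $z_1,\dots,z_t$ of $k(X)/k(U)$, and put $C=[k(X):k(U)(z)]$. Then
$$q^{\dim X}=[M:M^q]\le Cq^t\,[k(U)M^q:M^q]\le Cq^t\,[L:L^q]=Cq^{t+\dim S}.$$
Letting $q\to\infty$ gives $\dim S\ge\dim U$. So $\operatorname{Spf}S$ is a component of $\widehat U_y$, and it lies in $\mathcal Z$.

(b) The group $H$ is smooth and connected. For large $m$, the map
$$X^{2m}\to H,\qquad(x_i,x_i')_i\mapsto\prod_i\mu(x_i)\mu(x_i')^{-1},$$
is dominant. Its completion at $(x,\dots,x)$ factors through $\mathcal Z$. Now apply (a), noting that $\widehat H$ is integral. ∎

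**Lemma 5.2.** *Let $\mathcal A\subseteq\widehat G$ be a smooth formal subgroup with Zariski closure $N$. Then $N$ is a smooth connected subgroup of $G$, $\mathcal A$ is normal in $\widehat N$, and $\widehat{[N,N]}\subseteq\mathcal A$.*

*Proof.* The scheme $N$ is integral, and $\mathcal A\times\mathcal A$ is Zariski dense in $N\times N$. So $N$ is stable under $(a,b)\mapsto a^{-1}b$, and it is a smooth connected subgroup.

Let $N_n$ be its $n$-th Frobenius kernel, a finite normal subgroup scheme, and put $\mathcal A_n=\mathcal A\cap N_n$. The normalizer of $\mathcal A_n$ in $N$ is a closed subgroup scheme whose completion contains $\mathcal A$. It therefore equals $N$. As $\mathcal A=\bigcup_n\mathcal A_n$, the group $\mathcal A$ is normal in $\widehat N$.

Now $N$ acts by conjugation on $N_n/\mathcal A_n$. Commutators of points of $\mathcal A$ and of $N_n$ lie in $\mathcal A\cap N_n$, so $\mathcal A$ acts trivially. The kernel of the action is closed, so $N$ acts trivially. Hence the commutator map $\widehat N\times\widehat N\to\widehat N$ factors through $\mathcal A$. Apply Lemma 5.1(b). ∎

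*Proof of Theorem B.* **First suppose that $k$ is algebraically closed and $\mathcal A$ is smooth.** Let $N\supseteq V$ be the Zariski closure of $\mathcal A$. By Lemma 5.2 and (S2), there is a quotient map $\pi:\widehat N\to\widehat N/\mathcal A$.

The restriction of $\pi$ to $\widehat V$ is special by §4.1, and it is trivial on $\mathcal K$. By Theorem A, its image is a smooth formal subgroup $\mathcal C$ of dimension at most $\dim V-\dim\mathcal K$. So $\mathcal B=\pi^{-1}(\mathcal C)$ satisfies (1).

Lemma 5.1(b) gives $\widehat H\subseteq\mathcal B$. Since $\mathcal A$ is defined in $\mathcal B$ by $\dim\mathcal C$ equations,
$$\dim H-\dim(\widehat H\cap\mathcal A)\le\dim\mathcal C.\tag{8}$$
This proves (2). Inequality (2) depends only on $\mathcal A_{\rm red}$, and any formal subgroup containing $\widehat V$ contains $\widehat H$. So only the existence of $\mathcal B$ remains to be proved in general.

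**Now let $k$ and $\mathcal A$ be arbitrary.** Put $S=\mathcal O_{\mathcal K}$ and $s=\dim S$. The ring $S$ is finite and torsion-free over a subring $k[[t_1,\dots,t_s]]$, so it embeds in a finite free module over that subring. By flat base change, $\overline S=S\,\widehat\otimes_k\,\bar k$ is finite and torsion-free over $\bar k[[t_1,\dots,t_s]]$. Thus every component of $\mathcal K_{\bar k}$ has dimension $s$.

The map $\mathcal O_{V,1}\otimes_k\bar k\to\overline S$ is injective, and its source has a unique minimal prime. That prime is the contraction of a minimal prime of $\overline S$. So some component of $\mathcal K_{\bar k}$ has Zariski closure $(V_{\bar k})_{\rm red}$.

Apply the first case to this component and to $(\mathcal A_{\bar k})_{\rm red}$. We obtain a formal subgroup $\mathcal B'$ satisfying (1), whose ideal $I$ is nilpotent on $\mathcal A_{\bar k}$ and on $\widehat V_{\bar k}$. For large $q$, both germs lie in the subgerm defined by the $q$-th powers of the elements of $I$. This subgerm is the preimage of the twist $\mathcal B'^{(q)}$ under relative Frobenius. So it is a formal subgroup of dimension $\dim\mathcal B'$.

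Finally, let $\mathcal B\subseteq\widehat G$ be the formal subgroup generated by $\mathcal A$ and $\widehat V$. Its formation commutes with field extension, for the following reason. Subgerms of $\widehat G$ correspond to nonzero subcoalgebras of the distribution algebra $\bigcup_r(\mathcal O_{G,1}/\mathfrak m^r)^*$, and formal subgroups correspond to Hopf subalgebras. The Hopf subalgebra generated by given subcoalgebras is the algebra generated by them and their antipodes, and this commutes with scalar extension.

Hence $\dim\mathcal B=\dim\mathcal B_{\bar k}\le\dim\mathcal B'$, which gives (1). ∎

## 6. Proof of Theorem C

Since $L[[u]]$ is reduced, we may replace $\mathcal A$ by $\mathcal A_{\rm red}$. Let $N$ be its Zariski closure. The image of $g$ in $G/N$ is fixed by $\theta$, so it is a $k$-point.

Let $V$ be the locus of $g$ over $k$, and put $K=k(g)=k(V)$. After a left translation by a $k$-point, we may assume that $1\in V\subseteq N$. Then $H$ is the subgroup generated by $V$. Let $\pi:\widehat N\to\widehat N/\mathcal A$ be the quotient map. The special map $\pi|_{\widehat V}$ has cocycle $c_n=\pi(g_1^{-1}g_2)$.

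The formula $a\otimes b\mapsto a\,\theta(b)$ defines a homomorphism
$$P_n(K)\to L[u]/(u_1^q,\dots,u_\ell^q).$$
By hypothesis it sends $c_n$ to $1$, so it sends $E_n$ into $L$. Therefore $\theta(b)\equiv b$ modulo $(u_1^q,\dots,u_\ell^q)$ for all $b\in K_n$. It follows that $\bigcap_nK_n=k$, and that
$$[K:K_n]\ge\dim_L\Lambda_n,$$
where $\Lambda_n$ is the $L$-subalgebra of $L[u]/(u_1^q,\dots,u_\ell^q)$ spanned by $\theta(K)$.

We bound $\dim_L\Lambda_n$ from below in two ways.

* After renumbering the variables, $\Lambda_n\to L[u_1,\dots,u_\rho]/(u_1^q,\dots,u_\rho^q)$ is surjective on cotangent spaces, hence surjective. So $\dim_L\Lambda_n\ge q^\rho$.
* Choose $b\in K\setminus k$, and let $w\ge1$ be the order of $\theta(b)-b$. The powers $(\theta(b)-b)^j$ with $jw<q$ are linearly independent in $\Lambda_n$. So $\dim_L\Lambda_n\ge q/w$.

By Proposition 3.1, the cocycle factors through a smooth formal subgroup $\mathcal C$ with
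$$\dim\mathcal C\le\dim V-\max(1,\rho).$$
Lemmas 4.1 and 5.1(b) give $\widehat H\subseteq\pi^{-1}(\mathcal C)$. So (8) holds, and the theorem follows. ∎

## 7. Proof of Theorem D

We take $Y$ to be a scheme with a right $G$-action. A *stratification* assigns an isomorphism of torsors $\varepsilon_{z_1,z_2}:z_2^*Y\to z_1^*Y$ to any two points $z_1,z_2\in X(B)$ that agree modulo a nilpotent ideal. These isomorphisms are functorial in the $k$-algebra $B$, and they satisfy $\varepsilon_{z_1,z_2}\varepsilon_{z_2,z_3}=\varepsilon_{z_1,z_3}$.

For $y\in Y(k)$ above $x$, the formula $\sigma(z)=\varepsilon_{z,x}(y)$ defines a section $\widehat X_x\to\widehat Y_y$. Its image is the *formal leaf* $\mathcal L$ through $y$.

Identify $\widehat X_x\times\widehat G$ with $\widehat Y_y$ by $(z,g)\mapsto\sigma(z)g$. Let $\mathcal F:\widehat V\to\widehat G$ be the second coordinate. It is trivial on $\mathcal W$.

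For points $w_1,w_2$ of $Y$ that agree modulo a nilpotent ideal, define $c(w_1,w_2)\in\widehat G$ by
$$\varepsilon(w_2)=w_1\,c(w_1,w_2).$$
If $w_i=\sigma(z_i)g_i$, then $c(w_1,w_2)=g_1^{-1}g_2$. Applying the definition to the two tautological points over $P_n(\mathcal O_{V,y})$ shows that $\delta_n\mathcal F$ is defined over that ring. So $\mathcal F$ is special.

By Theorem A, $\widehat V\subseteq\widehat X_x\times\mathcal C$ for a smooth formal subgroup $\mathcal C$ with $\dim\mathcal C\le\dim V-\dim\mathcal W$.

Let $N$ be the Zariski closure of $\mathcal C$, and let $U$ be the closure of $VN$ in $Y$. Since $V$ dominates $X$, we have $\dim U\ge\dim X+\dim N$. By Lemma 5.1(a), applied to $V\times N\to Y$, the germ $\widehat X_x\times\widehat N$ contains a component of $\widehat U_y$.

The germ $\widehat X_x\times\widehat N$ is integral, because $X$ is normal and $N$ is smooth. Comparing dimensions shows that it equals that component. Hence $\dim U=\dim X+\dim N$ and $\mathcal L\subseteq\widehat U_y$.

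As $\mathcal L$ is Zariski dense, $U=Y$, and so $N=G$. Lemma 5.2 now gives $\dim\mathcal C\ge\dim[G,G]$. ∎

## 8. Applications

Here $k$ is algebraically closed. Following [K1], if $x$ is a morphism from an integral germ to another germ, $\operatorname{andeg}(x)$ denotes the dimension of its image. It is positive unless $x$ is constant.

### 8.1. Ordinary abelian varieties

**Corollary 8.1.** *Let $A$ be a torus of dimension $r$, let $B$ be an abelian variety, and let $\gamma:\widehat A\to\widehat B$ be an isomorphism. Let $x$ be a morphism from an integral germ to $\widehat A$ that factors through no proper algebraic subgroup. Then*
$$\operatorname{trdeg}_k k(x,\gamma(x))\ge r+\operatorname{andeg}(x).$$

*Proof.* Apply Theorem B to $G=A\times B$, the graph $\mathcal A$ of $\gamma$, and the image $\mathcal K$ of $(x,\gamma(x))$. The group $H$ projects onto $A$. So the torus $A/(H\cap A)$ is a quotient of $H/(H\cap A)$, which is an abelian subvariety of $B$. This torus is therefore trivial, and $A\subseteq H$.

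Thus $\mathcal B$ contains both $\widehat A$ and $\mathcal A$, so $\dim\mathcal B=2r$. Now use (1). ∎

In particular, let $C$ be any field of characteristic $p$, let $E/C$ be an ordinary elliptic curve, and let $\gamma:\widehat{\mathbb G}_m\to\widehat E$ be an isomorphism. If $x_1,\dots,x_r\in1+tC[[t]]$ are multiplicatively independent, the corollary over $\overline C$ gives
$$\operatorname{trdeg}_{C(t)}C\bigl(t,x_1,\dots,x_r,\gamma(x_1),\dots,\gamma(x_r)\bigr)\ge r.$$
This is the Specific Conjecture of [K2].

### 8.2. Drinfeld exponentials

**Corollary 8.2.** *Suppose that $k$ is complete for a nontrivial absolute value. Let $e_1,\dots,e_r$ be entire additive power series that are not polynomials, for example exponentials of Drinfeld modules. Let $x_1,\dots,x_r\in k[[t_1,\dots,t_\ell]]$ have no constant term. Suppose that they satisfy no nontrivial relation $\sum_i a_i(x_i)=0$ with additive polynomials $a_i$. Then*
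$$\operatorname{trdeg}_k k\bigl(x_1,\dots,x_r,e_1(x_1),\dots,e_r(x_r)\bigr)\ge r+\operatorname{andeg}(x).$$

*Proof.* Apply Theorem B in $\mathbb G_a^r\times\mathbb G_a^r$ to the graph $\mathcal A$ of $e=(e_1,\dots,e_r)$ and the image $\mathcal K$ of $(x,e(x))$. It suffices to show that $\dim\mathcal B\ge2r$.

Every proper closed subgroup of $\mathbb G_a^r$ is killed by a nonzero additive polynomial. So $H$ projects onto the first factor. Smooth connected subgroups of vector groups over $k$ are vector groups. Apply this to the reduced identity component of the preimage in $H$ of each coordinate axis. We obtain a homomorphism
$$\lambda:\mathbb G_a^r\to H,\qquad z\mapsto\bigl(a_1(z_1),\dots,a_r(z_r),\,b_1(z),\dots,b_r(z)\bigr),$$
with every $a_i\ne0$.

Put $h_i=e_i\circ a_i$ and $f_i(z)=h_i(z_i)-b_i(z)$. The closed fibre of
$$\widehat{\mathbb G}_a^r\times\mathcal A\to\mathcal B,\qquad(z,\alpha)\mapsto\lambda(z)-\alpha,$$
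has ring $k[[z]]/(f_1,\dots,f_r)$. It suffices to show that this ring is finite-dimensional over $k$.

For large $\tau\in|k^\times|$, choose $s_i\in|k^\times|$ such that $h_i$ has supremum norm $\tau$ on the disc $|z_i|\le s_i$. The norm of $h_i$ grows faster than any power of the radius, so $\log s_i=o(\log\tau)$. Hence, for large $\tau$, every polynomial $b_i$ has norm less than $\tau$ on the product of these discs.

Rescale this polydisc to the unit polydisc, and normalize the $f_i$. Each $f_i$ becomes a monic polynomial in $z_i$ of norm $1$ and degree $d_i\ge1$, plus a series of norm less than $1$. Repeated division by these polynomials converges. It shows that the Tate algebra quotient $k\langle z\rangle/(f_1,\dots,f_r)$ is spanned by the monomials $z^\nu$ with all $\nu_i<d_i$. Its completion at the origin is therefore finite-dimensional. ∎

The hypothesis on $x$ is Kowalski's *subgroup independence*. For Drinfeld modules one expects linear independence over the endomorphism ring to suffice. That stronger statement is not proved here.

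### 8.3. Serre–Tate coordinates

Let $X$ be the moduli space over $k$ of principally polarized abelian varieties of dimension $g$, with a fine level structure prime to $p$. At an ordinary point $x$, the Serre–Tate coordinates $t_{ij}$ identify $\widehat X_x$ with a formal subtorus of $\widehat{\mathbb G}_m^{g^2}$ [Ka].

**Corollary 8.3.** *Let $\mathcal A\subseteq\widehat X_x$ be a formal subtorus, and let $\mathcal K\subseteq\mathcal A$ be an integral subgerm with Zariski closure $V\subseteq X$. Then $\mathcal A$ and some irreducible component of $\widehat V_x$ containing $\mathcal K$ lie in a formal subtorus $\mathcal B$ satisfying (1).*

*In particular, the Zariski closure of a formal subtorus has a branch at $x$ that is a formal subtorus.*

*Proof.* Let $R$ be the image in $\mathcal O_{\mathcal K}$ of the henselization $\mathcal O_{V,x}^h$. The kernel lies over the zero ideal of $\mathcal O_{V,x}$, so it is a minimal prime. Thus $R$ is admissible. An excellent henselian local domain has integral completion, so $\operatorname{Spf}\widehat R$ is a component of $\widehat V_x$. It contains $\mathcal K$ as a Zariski dense subgerm.

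Over the strictly henselian ring $R$, the $q$-torsion of the universal abelian scheme is an extension of $(\mathbb Z/q)^g$ by $\mu_q^g$. Kummer theory attaches to this extension a matrix of classes in $R^\times/R^{\times q}$. By the construction of the Serre–Tate coordinates, their images in $\widehat R^\times/\widehat R^{\times q}$ are the classes of the $t_{ij}$.

So each coordinate has the form $t=fs^q$, with $f\in R^\times$ and $s\in\widehat R^\times$. Then $\delta_nt=f^{-1}\otimes f$. Hence the inclusion $\operatorname{Spf}\widehat R\to\widehat X_x$ is special.

Apply Theorem A to its composite with $\widehat X_x\to\widehat X_x/\mathcal A$, and let $\mathcal B$ be the preimage of the image $\mathcal C$. It is a smooth formal subgroup of a formal torus, hence a formal subtorus, and it satisfies (1).

If $\mathcal K=\mathcal A$, then $\dim\mathcal B\le\dim V$, and so $\mathcal B=\operatorname{Spf}\widehat R$. ∎

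The corollary does not assert that such a closure is the reduction of a Shimura subvariety. That is the subject of Chai's Tate-linear conjecture; see [Ji].
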